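\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\n}{\mathbf n}
\newcommand{\F}{\mathbf F}
\newcommand{\sH}{\mathsf H}
\newcommand{\se}{\mathsf e}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\PR}{\Psi_{\mathrm R}}
\newcommand{\PL}{\Psi_{\mathrm L}}
\DeclareMathOperator{\Tr}{Tr}
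\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Dirac spectrum and chiral symmetry breaking\\ for the 2D Yang--Mills measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the density of states of the Dirac operator in the Yang--Mills field on the whole plane, for the groups $U(N)$ and $SU(N)$ as $N\to\infty$. As a consequence, chiral symmetry is spontaneously broken in the continuum limit of planar two-dimensional QCD.

We first show that the density of states of the Wilson--Dirac operator has a continuum limit, at a rate independent of $N$. We then prove that, at 't~Hooft coupling $\lambda$, the number of eigenvalues of modulus at most $E$, per unit area and colour, tends to a function with derivative $\pi^{-1}E\coth t$, where $t\coth t=1+\pi E^2/\lambda$. This derivative is positive at $E=0$, and the quark condensate equals $\sqrt{\lambda/12\pi}$, the value predicted by Zhitnitsky.

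The main tool is a Lax pair for the nonlocal gap equation of Bars and Green. Its scattering problem is of Landau--Zener type, and the condensate is given by a trace formula.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This article concerns quarks in the Euclidean Yang--Mills (YM) field on $\R^2$. This field is a random connection $A$ with structure group $U(N)$ or $SU(N)$ and formal law
\begin{equation}\label{e:YM}
\mathcal Z^{-1}\exp\Big(-\frac N{2\lambda}\int_{\R^2}\Tr F_A^*F_A\,dx\Big)\,dA\;,
\end{equation}
where $F_A$ is the curvature and $\lambda>0$ is the 't~Hooft coupling. The measure is by now well understood. It was first constructed through its holonomies \cite{GKS89,Dri89}. On the torus it is also a random distribution \cite{Che19}, and it is the invariant measure \cite{CS26} of the Langevin dynamic built by Chandra, Chevyrev, Hairer and Shen on a Polish space of rough gauge orbits \cite{CCHS22}.

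One constructs a gauge theory in order to prove its non-perturbative predictions. For quarks, one of the main predictions is the spontaneous breaking of chiral symmetry. Banks and Casher \cite{BC80} recast it as a question about the random Dirac operator $\gamma_\mu(\partial_\mu+A_\mu)$. Let $\cN(E)$ be the number of its eigenvalues of modulus at most $E$, per unit area and colour. Up to a sign and a counterterm linear in $m$, the condensate $N^{-1}\langle\bar\psi\psi\rangle$ of a quark of mass $m$ is
\[
\Sigma(m)=\int_0^\infty\frac m{E^2+m^2}\,d\cN(E)\;,\qquad\text{so that}\qquad \Sigma(0+)=\frac\pi2\,\cN'(0)\;.
\]
For $A=0$ one has $\cN(E)=E^2/2\pi$ and the condensate vanishes with $m$. The symmetry is broken if the gauge field moves enough eigenvalues towards the origin to make $\cN$ grow linearly. In two dimensions a continuous symmetry should not break in a theory with finitely many fields \cite{Col73}, so the limit $N\to\infty$ has to precede the limit $m\to0$.

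There are two difficulties. The connection is a distribution on an unbounded domain, and the Dirac operator has to be controlled uniformly in $N$. Moreover, the only dimensionless parameter is $\lambda/E^2$, so the region $E\to0$ l is one of infinitely strong coupling.

\subsection{Outline of results}

We show that the mode number of the lattice Dirac operator has a continuum limit, uniformly in $N$, and that as $N\to\infty$ it converges to the function given by
\begin{equation}\label{e:law}
\cN(0)=0\;,\qquad \cN'(E)=\frac E\pi\coth t\;,\qquad\text{where}\quad t\coth t=1+\frac{\pi E^2}\lambda\;.
\end{equation}
In particular $\cN'(0)>0$ and $\Sigma(0+)=\sqrt{\lambda/12\pi}$. The same condensate is obtained when the quark determinant is included in the measure, provided that $N\to\infty$ precedes the continuum limit. To our knowledge, this is the first proof of spontaneous chiral symmetry breaking in a continuum limit of a non-abelian gauge theory.

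The proof has three steps. The first is a comparison between the Wilson--Dirac operators at spacings $a$ and $2a$. It uses only the fact that the holonomy around a rectangle differs from $1$ by the square root of the area. This condition is a gauge-invariant $L^p$ analogue of the bound on triangles that underlies the state space of \cite{CCHS22}. The comparison allows us to replace the YM field by a smooth field and to send $N\to\infty$ first. In the second step we sum the planar expansion of that field and arrive at the \emph{gap equation}
\begin{equation}\label{e:gapintro}
p\,\sigma_3+m\,\sigma_1-\tfrac\lambda4\,|\partial_p|\,\n(p)=\se(p)\,\n(p)\;,\qquad \n^2=1\;,
\end{equation}
for a real symmetric traceless $2\times2$ matrix $\n(p)$ and a real function $\se(p)$. In the third step we show that \eqref{e:gapintro} is the compatibility condition for two linear ODEs, one in each half-plane. Their scattering data are explicit and determine $\Sigma(m)$. We only need to do this for large $m$, since a Stieltjes transform is determined by its values on an interval.

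\subsection{Relation to previous work}

The planar theory was introduced by 't~Hooft \cite{tH74}, and the gap equation is due to Bars and Green \cite{BG78}. Zhitnitsky \cite{Zhi85} derived the value of $\Sigma(0+)$ from a sum rule over 't~Hooft's mesons, and Burkardt \cite{Bur96} extended this to a formula for all masses. Numerical solutions of the gap equation agree with these predictions \cite{Li86,JLLX17}. These arguments are formal or numerical. We have not seen the density \eqref{e:law} stated elsewhere, although it is what one should obtain by continuing Burkardt's formula to imaginary mass. Our proof does not use the mesons. The linear equation for the mesons has an integrable structure, found by Fateev, Lukyanov and Zamolodchikov \cite{FLZ09}. We do not know of an earlier Lax pair for the nonlinear equation \eqref{e:gapintro}.

On the rigorous side, Salmhofer and Seiler \cite{SS91} proved chiral symmetry breaking for staggered quarks on a fixed lattice at infinite bare coupling, far from the continuum limit. Klimek and Kondracki \cite{KK87} sketched a construction of two-dimensional QCD for $SU(2)$. The large $N$ limit of Wilson loops on the plane is L\'evy's master field \cite{Lev17}. Recent work gives new constructions of the YM measure \cite{CKM26,DN26} and a construction of the non-abelian Yang--Mills--Higgs measure on the torus \cite{BCHZ26}. These results do not address the spectrum of the Dirac operator.

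Several of our tools are borrowed. The formula for the square of the Wilson--Dirac operator is standard \cite{Neu00}, and what we add is a multiscale treatment of its curvature term. Equation \eqref{e:gapintro} describes half-harmonic maps in an external field, and Lemma~\ref{l:F} adapts the Hopf differential argument for such maps, see \cite{MS15}. The matrix $K$ of Lemma~\ref{l:lax} resembles the boundary matrices of Sklyanin \cite{Skl87}. A Lax pair of a different kind, for half-wave maps without external field, is given in \cite{GL18}. Lemma~\ref{l:modulus} is Landau's derivation of the Landau--Zener formula, and the trace formula follows the pattern of \cite{ZF71}.

\subsection{Open problems}

When the quark determinant is included, we do not exchange the continuum limit with the limit $N\to\infty$. We also say nothing about the limit $E\to0$ at fixed $N$, nor about the local statistics of the eigenvalues. It would be interesting to know whether the Lax pair describes the planar theory at positive quark density.

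\subsection{Outline of the paper}

Section~\ref{s:main} states the results. Section~\ref{s:dirac} contains the comparison between lattice spacings, and Section~\ref{s:smooth} the approximation by smooth fields. We derive the gap equation in Section~\ref{s:planar} and prove the trace formula in Section~\ref{s:exact}. The proofs of the main results are completed in Section~\ref{s:proofs}.

\subsection{Notation and conventions}

We fix $\lambda>0$ and write $\kappa=\lambda/4$. Lattice spacings are of the form $a=2^{-j}$ with $j\ge0$. Points of $\R^2$ are $x=(x_0,x_1)$ and momenta are $k=(\omega,p)$. We write $\jb p=(1+|p|^2)^{1/2}$ and $\tr=N^{-1}\Tr$ on $N\times N$ matrices. The Pauli matrices are $\sigma_1,\sigma_2,\sigma_3$, and
\[
\gamma_0=\sigma_2\;,\qquad\gamma_1=\sigma_1\;,\qquad\gamma_5=\sigma_3\;,\qquad P_\mu^\pm=\tfrac12(1\pm\gamma_\mu)\;.
\]
For an operator $X$ we set $\Re X=(X+X^*)/2$. If $\tau$ is a finite trace on a von Neumann algebra, the norms $\|X\|_p=\tau(|X|^p)^{1/p}$ satisfy H\"older's inequality, and $\|X\|_\infty$ is the operator norm. For semicircular families and Wick's formula we refer to \cite{NS06}, and for Hardy spaces to \cite{Gar81}.

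\section{Main results}\label{s:main}

\subsection{The mode number and its continuum limit}

Let $G$ be $U(N)$ or $SU(N)$, with the metric $N\Tr X^*Y$ on its Lie algebra, and let $q_t$ be the density of Brownian motion on $G$ at time $t$. The holonomies $u_\mu(x)$ of the YM measure along the links of $a\Z^2$ have a law $\P$ whose marginal on every box is
\[
\prod_{\text{plaquettes }P}q_{\lambda a^2}(u_{\partial P})\prod_{\text{links}}du\;.
\]
We take this as the definition of \eqref{e:YM}, see \cite{Dri89}. By the semigroup property, multiplying links in pairs maps the law at spacing $a$ to the law at spacing $2a$.

On $\ell^2(a\Z^2,\C^2\otimes\C^N)$, define the covariant shifts $(U_\mu\psi)(x)=u_\mu(x)\psi(x+ae_\mu)$ and the Wilson--Dirac operator
\begin{equation}\label{e:D}
D=D_0+D_1\;,\qquad D_\mu=a^{-1}\big(1-P_\mu^+U_\mu^{-1}-P_\mu^-U_\mu\big)\;,\qquad \sH=\gamma_5D\;.
\end{equation}
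The operator $\sH$ is self-adjoint, $\sH^2=D^*D$, and $\|\sH\|\le4/a$. As in \cite{GL09}, the \emph{mode number} is
\[
\cN_{a,N}(E)=\frac1{Na^2}\,\E\Tr\big[\mathbf 1_{[-E,E]}(\sH)(0,0)\big]\;,\qquad E\ge0\;,
\]
where $X(x,y)$ denotes the matrix kernel of $X$. For $m>0$ we set
\begin{equation}\label{e:S}
\cS_{a,N}(m)=\int_{[0,\infty)}\Big(\frac1{E^2+m^2}-\frac1{E^2+1}\Big)d\cN_{a,N}(E)\;,\qquad\Sigma_{a,N}(m)=m\,\cS_{a,N}(m)\;.
\end{equation}

\begin{theorem}[Continuum limit]\label{t:cont}
For every $N$, the measures $d\cN_{a,N}$ converge vaguely as $a\to0$ to a measure $d\cN_{0,N}$. For every $m>0$ the limit $\cS_{0,N}(m)=\lim_{a\to0}\cS_{a,N}(m)$ exists, and
\[
\sup_N|\cS_{a,N}(m)-\cS_{0,N}(m)|\le Ca^{1/3}\;,
\]
where $C$ depends only on $m$ and $\lambda$.
\end{theorem}

\subsection{The planar law and chiral symmetry breaking}

For $E>0$ let $t>0$ be the solution of $t\coth t=1+\pi E^2/\lambda$. The function in \eqref{e:law} is
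\begin{equation}\label{e:N}
\cN(E)=\frac\lambda{4\pi^2}\Big(2t-\coth t+\frac t{\sinh^2t}\Big)\;.
\end{equation}
Let $\cS$ and $\Sigma$ be defined from $\cN$ by \eqref{e:S}. The following is our main result.

\begin{theorem}[Planar law]\label{t:law}
Let $N\to\infty$ and $a\to0$ in any manner, the value $a=0$ being allowed. Then $\cN_{a,N}(E)\to\cN(E)$ for every $E>0$, and $\cS_{a,N}(m)\to\cS(m)$ for every $m>0$.
\end{theorem}

\begin{remark}
For large $E$, formula \eqref{e:N} gives $\cN(E)=E^2/2\pi+\lambda/4\pi^2+O(E^2e^{-2\pi E^2/\lambda})$. Thus the gauge field adds $\lambda/4\pi^2$ states per unit area and colour to the low-lying spectrum, and changes the density of the high-lying spectrum only by a Gaussian tail.
\end{remark}

To interpret $\Sigma$, recall the twisted mass formulation of lattice quarks \cite{FGSW01}. A doublet of quarks has action $\bar\psi(D+im\gamma_5\tau_3)\psi$, where $\tau_3$ is a Pauli matrix acting on flavour. At $m=0$ there is an exact flavour symmetry that reverses the sign of $\bar\psi i\gamma_5\tau_3\psi$. In the continuum, a change of variables turns this field into $\bar\psi\psi$ and this symmetry into a chiral symmetry. Integrating out the doublet gives the weight $\det(\sH^2+m^2)$ and, up to a sign, the order parameter $m\Tr(\sH^2+m^2)^{-1}$ per flavour. The subtraction in \eqref{e:S} removes its logarithmic divergence and is linear in $m$.

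For a square box $Q$ of area $|Q|$, let $\sH_Q$ be the compression of $\sH$ to the sites of $Q$. Fix a number $n\ge0$ of doublets, let $\P_Q$ be the probability measure proportional to $\det(\sH_Q^2+m^2)^n\,\P$, and set
\[
\Sigma^Q_{a,N}(m)=\frac m{N|Q|}\,\E_Q\Tr\big[(\sH_Q^2+m^2)^{-1}-(\sH_Q^2+1)^{-1}\big]\;.
\]

\begin{theorem}[Chiral symmetry breaking]\label{t:chiral}
One has
\[
\lim_{m\downarrow0}\Sigma(m)=\sqrt{\frac\lambda{12\pi}}\;.
\]
Furthermore, for every $n\ge0$ and $m>0$,
\[
\lim_{a\to0}\;\limsup_{N\to\infty}\;\limsup_{Q\uparrow\R^2}\;\big|\Sigma^Q_{a,N}(m)-\Sigma(m)\big|=0\;.
\]
\end{theorem}

\section{Wilson--Dirac operators for rough connections}\label{s:dirac}

\subsection{Admissible fields}

\begin{definition}
A \emph{field} is a pair of unitaries $U_0,U_1$ in a von Neumann algebra with a faithful normal tracial state $\tau$, such that $\tau(w)=0$ for every word $w$ in $U_0^{\pm1},U_1^{\pm1}$ whose lattice path is not closed. It is \emph{admissible} at spacing $a$, with constants $(K_p)_{1\le p<\infty}$, if
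\begin{equation}\label{e:H}
\|[U_0^j,U_1^k]\|_p\le K_p\,a\sqrt{jk}\qquad\text{for all }j,k\ge1\text{ and }p<\infty\;.
\end{equation}
\end{definition}

Consider random unitary links whose Wilson loop expectations are translation invariant. Then $\tau(w)=\E\tr w(0,0)$ is a tracial state on the free group, and the GNS construction yields a field. We extend $\tau$ to $2\times2$ matrices by the unnormalised trace and define $D$ and $\sH$ by \eqref{e:D}. Then $\int f\,d\cN_{a,N}=a^{-2}\tau f(|\sH|)$. For a general field we take this as the definition of the mode number, and define $\cS$ by \eqref{e:S}.

If $(U_0,U_1)$ is admissible at spacing $a\le1/2$, then $(U_0^2,U_1^2)$ is admissible at spacing $2a$ with the same constants. Objects built from the latter field carry a prime. For real $m\ne0$ we write $R(m)=(m+i\sH)^{-1}$, so that $R(m)^*=-R(-m)$ and $\|\sH R(m)\|_\infty\le1$.

\begin{proposition}\label{p:compare}
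Let the field be admissible at spacing $a\le1/2$, and let $R_j=R(m_j)$ for non-zero real $m_1,\dots,m_4$. Then
\[
\big|a^{-2}\tau(R_1R_2R_3R_4)-(2a)^{-2}\tau(R_1'R_2'R_3'R_4')\big|\le Ca^{1/3}\;,
\]
where $C$ depends only on the $m_j$ and on $(K_p)$.
\end{proposition}

The proof is given at the end of this section. We write $X=\cO(a^\beta)$ if $\|X\|_p\le C_{p,\varsigma}\,a^{\beta-\varsigma}$ for all $p<\infty$ and $\varsigma>0$, with constants that depend only on the masses and on $(K_p)$. The exponents add under products.

\subsection{A priori bounds}

The curvature $a^{-2}[U_0,U_1]$ is of size $a^{-1}$. The next lemma shows that its large part is a covariant derivative.

\begin{lemma}\label{l:comm}
Let $U,V$ be unitaries with $\|[U^j,V^k]\|_p\le2K_pa\sqrt{jk}$ for all $j,k,p$. Then
\begin{align}
[U,V]&=Z+(1-U)Y_1+Y_2(1-U)+(1-V)Y_3+Y_4(1-V)\;,\label{e:c1}\\
[U,V]&=\tilde Z+(1-U)\tilde Y_1+\tilde Y_2(1-U)\;,\label{e:c2}
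\end{align}
with $\|Z\|_\infty\le2a^2$, $Y_i=\cO(a)$, $\tilde Z=\cO(a^{3/2})$ and $\tilde Y_i=\cO(a^{1/2})$.
\end{lemma}

\begin{proof}
Let $C_{j,k}=[U^j,V^k]/jk$, so that $\|C_{j,k}\|_p\le2K_pa/\sqrt{jk}$. The identity $[U^{2j},X]=U^j[U^j,X]+[U^j,X]U^j$ gives
\[
C_{j,k}=C_{2j,k}+\tfrac12(1-U^j)C_{j,k}+\tfrac12C_{j,k}(1-U^j)\;,
\]
and likewise in the second index. Here $1-U^j$ is $1-U$ times a commuting operator of norm at most $j$. Let $r=1/a$. For \eqref{e:c1}, double the two indices alternately from $(1,1)$ to $(r,r)$ and take $Z=C_{r,r}$. Each of the $2\log_2r$ steps contributes at most $CK_pa$ to $\|Y_i\|_p$. For \eqref{e:c2}, double only the first index and take $\tilde Z=C_{r,1}$. The step from $j$ to $2j$ contributes at most $K_pa\sqrt j$ to $\|\tilde Y_i\|_p$.
\end{proof}

The lemma applies to the pairs $(U_0^{\pm1},U_1^{\pm1})$ and $(U_0^{\pm2},U_1)$, in either order. Write $\nabla_\mu=1-U_\mu$ and $\Delta=\sum_\mu\nabla_\mu^*\nabla_\mu$. Note that $\nabla_\mu^*=-U_\mu^{-1}\nabla_\mu$.

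\begin{lemma}\label{l:apriori}
Let $R=R(m)$. Then $\nabla_\mu R$ and $R\nabla_\mu$ are $\cO(a)$. Furthermore, for every $\varsigma>0$ there is $p>2$ such that $\|R\|_p\le Ca^{1-\varsigma}$.
\end{lemma}

\begin{proof}
We have $aD_\mu=\gamma_\mu s_\mu+w_\mu$ with $s_\mu=(U_\mu-U_\mu^{-1})/2$ and $w_\mu=\nabla_\mu^*\nabla_\mu/2$. Expanding $D^*D$ gives
\begin{equation}\label{e:lich}
a^2\sH^2=\Delta+\nabla_0^*w_1\nabla_0+\Re\big(\nabla_0^*[\nabla_0,w_1]\big)-\gamma_0\gamma_1[s_0,s_1]+\gamma_1[w_0,s_1]+\gamma_0[w_1,s_0]\;.
\end{equation}
The second term is non-negative, and $[\nabla_0,w_1]=\cO(a)$. We apply \eqref{e:c1} to the last three terms. This shows that
\[
a^2\sH^2\ge\Delta-Ca^2+\sum_i\Re(\nabla_{\mu_i}^*Y_i)
\]
for a bounded number of operators $Y_i=\cO(a)$. Since $\Re(\nabla^*Y)\ge-\epsilon\nabla^*\nabla-(4\epsilon)^{-1}Y^*Y$, we obtain $\Delta\le C(a^2\sH^2+a^2+\sum_iY_i^*Y_i)$. Multiplying by $R^*$ on the left and $R$ on the right, and taking $L^{p/2}$ norms, gives $(\Delta+a^2)^{1/2}R=\cO(a)$. Hence $\nabla_\mu R=\cO(a)$. The bound on $R\nabla_\mu$ follows by taking adjoints and replacing $m$ by $-m$.

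The operator $(\Delta+a^2)^{-1}$ is a convergent sum of words with positive coefficients. Its trace is therefore at most its value for the trivial links, which is $O(\log(2/a))$. By H\"older's inequality, $\|R\|_q\le C_{q,\varsigma}a^{1-\varsigma}$ for every $q<2$ and $\varsigma>0$. The last claim follows from $\|R\|_p^p\le|m|^{q-p}\|R\|_q^q$, with $p$ and $q$ close to $2$.
\end{proof}

\subsection{Comparison of two lattice spacings}

Let $A_\mu=(1+U_\mu)/2$ and $A=A_0A_1$.

\begin{lemma}\label{l:inter}
One has $AR'(m)-R(m)A=\cO(a^{1/2})$.
\end{lemma}

\begin{proof}
The left-hand side equals $iR\gamma_5(DA-AD')R'$. Lemma~\ref{l:apriori}, applied to both fields, shows that $R\nabla_\mu$ and $(1-U_\mu^2)R'$ are $\cO(a)$, and hence that $D_\mu'R'=\cO(1)$. A direct computation gives
\[
D_\mu A_\mu=N_\mu D_\mu'\;,\qquad N_\mu=P_\mu^+U_\mu+P_\mu^-=A_\mu-\tfrac12\gamma_\mu\nabla_\mu\;.
\]
It follows that
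\begin{align*}
D_0A-AD_0'&=N_0[D_0',A_1]-\tfrac12\gamma_0\nabla_0A_1D_0'\;,\\
D_1A-AD_1'&=[D_1,A_0]A_1-\tfrac12\gamma_1A_0\nabla_1D_1'\;.
\end{align*}
The last term of each line contributes $\cO(a)$. For the second line we use here that $A_0\nabla_1=\nabla_1-\frac12\nabla_0\nabla_1$.

The commutator $[D_0',A_1]$ is $a^{-1}$ times a combination of $[U_0^{\pm2},U_1]$ with spin matrices as coefficients. We apply \eqref{e:c2} with $U=U_0^{\pm2}$. A factor $1-U$ on the left commutes with $N_0$ and can be placed next to $R$, while a factor on the right is already next to $R'$. The contribution is therefore $a^{-1}\big(\cO(a^{3/2})+\cO(a)\cO(a^{1/2})\big)=\cO(a^{1/2})$. The term $[D_1,A_0]A_1$ is treated in the same way with $U=U_1^{\pm1}$, using $(1-U_1)A_1=(1-U_1^2)/2$ for the factor on the right.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:compare}]
Let $X'=R_1'R_2'R_3'R_4'$. It is a limit of combinations of words in $U_0^{\pm2},U_1^{\pm2}$, so $\tau(U_0X')$, $\tau(U_1X')$ and $\tau(U_0U_1X')$ vanish. Hence $(2a)^{-2}\tau(X')=a^{-2}\tau(AX')$. We move $A$ to the right through the four resolvents by Lemma~\ref{l:inter}, and then remove it using $R_4(A-1)=\cO(a)$. Each of the five error terms is a product of three resolvents and one factor $\cO(a^{1/2})$. We bound two of the resolvents in $L^p$ by Lemma~\ref{l:apriori}, and the third in operator norm. Each error is then at most $Ca^{-2}a^{2-2\varsigma}a^{1/2-\varsigma}$, and we take $\varsigma=1/18$.
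\end{proof}

\begin{remark}\label{r:normal}
Since $R(m)R(-m)=-(\sH^2+m^2)^{-1}$, we have
\begin{equation}\label{e:stielt}
\cS(m)=(1-m^2)\,a^{-2}\tau\big(R(m)R(-m)R(1)R(-1)\big)=(1-m^2)\int_{[0,\infty]}\frac{E^2+1}{E^2+m^2}\,\rho(dE)\;,
\end{equation}
with $\rho=(E^2+1)^{-2}d\cN$. Summing Proposition~\ref{p:compare} over the scales between $a$ and $1$ bounds the mass of $\rho$ in terms of $(K_p)$. Functions of the form \eqref{e:stielt}, with $\rho$ a measure of bounded mass on the compact space $[0,\infty]$, form a compact family. They are real analytic and vanish at $m=1$. Each of them determines $\rho$, since its derivatives at $m=1$ give the moments of $(E^2+1)^{-1}$. Consequently, if $\cS(m)-\cS(m')$ converges along a sequence for all $m,m'$ in some interval, then $\cS$ converges everywhere and $\rho$ converges weakly.
\end{remark}

\section{Smooth approximations of the Yang--Mills measure}\label{s:smooth}

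In this section $G=U(N)$. For $L>0$ let $V_L(x_1)=\frac12(L-|x_1|)_+$. Let $X(\cdot,x_1)$, $x_1\in\R$, be jointly Gaussian two-sided Hermitian Brownian motions with covariations
\[
d\big\langle X_{ij}(\cdot,x_1),X_{kl}(\cdot,y_1)\big\rangle_s=\lambda N^{-1}\delta_{il}\delta_{jk}V_L(x_1-y_1)\,ds\;.
\]
Fix an even smooth probability density $\varrho$ supported in $[-1,1]$. Let $\varrho_\eps=\eps^{-1}\varrho(\cdot/\eps)$ and $\chi_\eps=\varrho_\eps*\varrho_\eps$. The field $B=\varrho_\eps*\partial_0X$, where the convolution is in $x_0$, is stationary. Its covariance is $N^{-1}\delta_{il}\delta_{jk}$ times
\begin{equation}\label{e:cov}
\mathsf C(x)=\lambda\,\chi_\eps(x_0)\,V_L(x_1)\;.
\end{equation}
We consider the holonomies of the connection $iB\,dx_0$. Thus $u_1=1$, and $u_0(x)$ is the ordered exponential of $iB(\cdot,x_1)$ over $[x_0,x_0+a]$. The ordered exponential of $iY$ is the solution of $\dot u=u\,iY$ started from $1$. We write $\cS^{\eps,L}_{a,N}$ for the function \eqref{e:S} of this field. On random matrices we use the norms $\|Y\|_p=(\E\tr|Y|^p)^{1/p}$.

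\begin{lemma}\label{l:dyson}
Let $Y$ be a continuous centred Hermitian Gaussian process on an interval, with covariance $N^{-1}\delta_{il}\delta_{jk}\,c(s,s')$, and let $\sigma^2=\iint|c|$. Let $g$ be a continuous deterministic unitary path, and let $u$ be the ordered exponential of $igYg^{-1}$. Then, with constants independent of $N$,
\[
\|u-1\|_p\le C_p\,\sigma\;,\qquad\Big\|u-1-i\int gYg^{-1}\Big\|_p\le C_p\,\sigma^2\;.
\]
\end{lemma}

\begin{proof}
Let $I_n$ be the $n$th iterated integral of $igYg^{-1}$, and let $p$ be even. In Wick's formula for $\E\tr|I_n|^p$, each pairing contributes a product of covariances, a non-positive power of $N$, and a product of normalised traces of unitaries. Taking absolute values and symmetrising the $p$ simplices gives $\|I_n\|_p^p\le(np-1)!!\,\sigma^{np}/n!^p$. Hence $\|I_n\|_p\le(np)^{n/2}\sigma^n/n!$, and we can sum over $n$ when $\sigma\le1$. For $\sigma>1$, use that $u$ is unitary and $\|I_1\|_p\le\sqrt p\,\sigma$.
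\end{proof}

\begin{lemma}\label{l:adm}
The smooth fields are admissible, with constants depending only on $\lambda$.
\end{lemma}

\begin{proof}
We have to compare the ordered exponentials $u^\pm$ of $iB(\cdot,x_1)$ and $iB(\cdot,x_1+ka)$ over an interval of length $ja$. Write these two processes as $i(Y_0\pm Y_1)$. Then $Y_0$ and $Y_1$ are independent, and the covariance of $Y_1$ is at most $\lambda ka\,\chi_\eps/4$. Condition on $Y_0$, and let $g$ be the ordered exponential of $iY_0$. Then $u^\pm g^{-1}$ is the ordered exponential of $\pm igY_1g^{-1}$, and Lemma~\ref{l:dyson} applies with $\sigma^2\le\lambda a^2jk/4$.
\end{proof}

\begin{lemma}\label{l:wz}
For every lattice loop of width at most $L$ in the direction $x_1$, the Wilson loop expectation of the smooth field converges as $\eps\to0$ to that of the YM measure, uniformly in $N$.
\end{lemma}

\begin{proof}
Let $u^\eps$ be the holonomy of a link in the direction $x_0$, and let $u$ be the corresponding solution of the Stratonovich equation $du=u\circ i\,dX$. We first show that $\|u^\eps-u\|_2\to0$ uniformly in $N$. Constants may depend on $L$.

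Cut the link into $r$ intervals of length $h=a/r>2\eps$. Let $u_j$ be the Stratonovich solution over the $j$th interval. Let $\tilde u_j$ be the ordered exponential of $iB$ over the same interval, shortened by $\eps$ at both ends. The pairs $(u_j,\tilde u_j)$ are independent. By Lemma~\ref{l:dyson} and It\^o's isometry,
\[
\Big\|u^\eps-\prod_j\tilde u_j\Big\|_2\le Cr\sqrt\eps\;,\qquad\|\tilde u_j-u_j\|_2\le C(h+\sqrt\eps)\;.
\]
The law of $X$ is invariant under unitary conjugation and under $X\mapsto-\bar X$. Hence $\E\,\tilde u_ju_j^*$ is a real multiple $c_j$ of the identity, and $2(1-c_j)=\|\tilde u_j-u_j\|_2^2$. Therefore
\[
\Big\|\prod_j\tilde u_j-u\Big\|_2^2=2\Big(1-\prod_jc_j\Big)\le\sum_j\|\tilde u_j-u_j\|_2^2\le Cr(h^2+\eps)\;.
\]
Letting $\eps\to0$ and then $r\to\infty$ proves the claim.

It remains to identify the law of the Stratonovich links in a box of width at most $L$, which we do as in \cite{GKS89,Dri89}. Let $u_y(s)$ be the solution along the line $x_1=y$, started at the bottom of the box. The process $Z_y=u_{y+a}u_y^{-1}$ solves
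\[
dZ_y=Z_y\circ i\,d\tilde X_y\;,\qquad d\tilde X_y=u_y\,d\big(X(\cdot,y+a)-X(\cdot,y)\big)\,u_y^{-1}\;.
\]
The last integral has no It\^o correction, since the covariation of a commutator $[X(\cdot,y),X(\cdot,y')]$ vanishes. In the box, the differences $X(\cdot,y+a)-X(\cdot,y)$ are independent Brownian motions with rate $\lambda a$. By L\'evy's characterisation, so are the $\tilde X_y$. After the gauge transformation by $u_y(s)$, the links in the direction $x_0$ are trivial, and those in the direction $x_1$ are the values of the independent Brownian motions $Z_y^{-1}$. This is the YM measure in the temporal gauge.
\end{proof}

For even $p$, the $p$th power of the left-hand side of \eqref{e:H} is a combination of Wilson loop expectations. Hence the YM field is admissible with constants depending only on $\lambda$.

Let $(\mathsf B(x))_{x\in\R^2}$ be a semicircular family with covariance \eqref{e:cov}, in a von Neumann algebra with tracial state $\varphi$. Its moments are given by Wick's formula restricted to non-crossing pairings. It is bounded and uniformly continuous in operator norm. Let $\cS^{\eps,L}_{a,\infty}$ be the function \eqref{e:S} for the holonomies of $i\mathsf B\,dx_0$. Expand a Wilson loop of the smooth field in iterated integrals. The bound in the proof of Lemma~\ref{l:dyson} dominates the series uniformly in $N$, and crossing pairings are $O(N^{-2})$. So the Wilson loop converges to that of $\mathsf B$ as $N\to\infty$. In particular the field of $\mathsf B$ is admissible too.

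\begin{proposition}\label{p:reduce}
Theorem~\ref{t:cont} holds for $U(N)$, and the limits $\cS^{\eps,L}_{0,N}=\lim_{a\to0}\cS^{\eps,L}_{a,N}$ exist for $N\le\infty$. For every $m>0$,
\[
\lim_{N\to\infty}\cS^{\eps,L}_{0,N}(m)=\cS^{\eps,L}_{0,\infty}(m)\;,\qquad\lim_{L\to\infty}\limsup_{\eps\to0}\;\sup_{N<\infty}\big|\cS^{\eps,L}_{0,N}(m)-\cS_{0,N}(m)\big|=0\;.
\]
\end{proposition}

\begin{proof}
By Proposition~\ref{p:compare} and \eqref{e:stielt}, all these functions converge as $a\to0$, with an error $Ca^{1/3}$ that is uniform in $N$, $\eps$ and $L$. Vague convergence follows from Remark~\ref{r:normal}. It is therefore enough to prove the two limits at a fixed $a>0$. There $\cS(m)$ is the trace of a continuous function of $\sH$, and $\|\sH\|\le4/a$. It can thus be approximated, uniformly over all fields, by a finite combination of Wilson loop expectations. We conclude by Lemma~\ref{l:wz} and the preceding paragraph.
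\end{proof}

\section{The planar limit and the gap equation}\label{s:planar}

\subsection{The gap equation}

Let
\[
\nu_L(p)=\frac{\hat V_L(p)}\pi=\frac{1-\cos Lp}{\pi p^2}\;,\qquad\Lambda_Lf(p)=\int\nu_L(p-q)\,\delta f\,dq\;,\qquad\delta f=f(p)-f(q)\;.
\]
Then $\int\nu_L=L$, and $\Lambda_L=L-\nu_L*{}$ is the Fourier multiplier with symbol $\min(|x_1|,L)$. We set
\[
h_0(p)=p\sigma_3+m\sigma_1\;,\qquad\Omega=\sqrt{p^2+m^2}\;,\qquad\theta_0=\arctan(p/m)\;.
\]
For a real function $\theta$ we write $\n=\sigma_3\sin\theta+\sigma_1\cos\theta$. We say that $\theta$ solves the gap equation if
\begin{equation}\label{e:gap}
h_0-\kappa\Lambda_L\n=\se\,\n
\end{equation}
for some real function $\se$.

\begin{lemma}\label{l:gap}
There are $m_*$ and $C$, depending only on $\lambda$, with the following property. For all $L>0$ and $m>m_*$, equation \eqref{e:gap} has an odd solution $\theta_L=\theta_0+\eta$ with $\se>0$ and
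\begin{equation}\label{e:eta}
|\eta|+m|\eta'|\le C\,m^{1/2}\,\Omega^{-5/2}\;.
\end{equation}
Furthermore $I_L(m)=\int\big(m^{-1}\cos\theta_L-\jb p^{-1}\big)dp$ is real analytic on $(m_*,\infty)$.
\end{lemma}

\begin{proof}
The two components of \eqref{e:gap} are
\begin{equation}\label{e:gap2}
\Omega\sin\eta+\kappa\int\nu_L(p-q)\sin\delta\theta\,dq=0\;,\qquad\se=\Omega\cos\eta-\kappa\int\nu_L(p-q)(1-\cos\delta\theta)\,dq\;.
\end{equation}
Rescaling $p$, we may take $m=1$, at the price of replacing $L$ by $mL$ and $\kappa$ by the small number $g=\kappa/m^2$. The following bounds are uniform in $L$.

Suppose that $|f^{(j)}|\le\jb p^{-s-j}$ for $j\le2$. The kernel $\nu_L$ is even and bounded by $2/\pi p^2$. Using Taylor's formula for $|p-q|\le\jb p/2$ and the size of $f$ elsewhere, we get
\begin{equation}\label{e:Lam}
|\Lambda_Lf|\le C\jb p^{-1}\quad\text{if }s=0\;,\qquad|\Lambda_Lf|\le C\jb p^{-3/2}\quad\text{if }s\ge1\;.
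\end{equation}
Let $\mathcal B_s$ be the space of $C^1$ functions with finite norm $\sup\jb p^s(|f|+|f'|)$. The operator $\Omega+g\Lambda_L=(\Omega+gL)-g\nu_L*{}$ has a positivity preserving inverse $\mathcal G$ on bounded functions, given by a Neumann series. For small $g$, \eqref{e:Lam} gives $(\Omega+g\Lambda_L)\jb p^{-5/2}\ge\frac12\jb p^{-3/2}$, so $\mathcal G\jb p^{-3/2}\le2\jb p^{-5/2}$. Since $(\mathcal Gf)'=\mathcal G(f'-\Omega'\mathcal Gf)$, the map $\mathcal G\colon\mathcal B_{3/2}\to\mathcal B_{5/2}$ is bounded.

The first equation in \eqref{e:gap2} reads $\eta=\mathcal G\mathcal F(\eta)$, where
\[
\mathcal F(\eta)=\Omega(\eta-\sin\eta)+g\int\nu_L(p-q)(\delta\eta-\sin\delta\theta)\,dq\;.
\]
By \eqref{e:Lam}, $\mathcal F(0)=g(\sin\theta_0\,\Lambda_L\cos\theta_0-\cos\theta_0\,\Lambda_L\sin\theta_0)$ has norm $O(g)$ in $\mathcal B_{3/2}$. The differential is
\[
\mathcal F'(\eta)w=\Omega(1-\cos\eta)\,w+g\int\nu_L(p-q)(1-\cos\delta\theta)\,\delta w\,dq\;.
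\]
Let $\|\eta\|_{\mathcal B_{5/2}}\le r\le1$. Then $|\delta\theta|\le C\min(1,|p-q|)$. The integrand, and its derivative in $p$ at fixed $p-q$, are thus bounded by $C\jb{p-q}^{-2}(\jb p^{-5/2}+\jb q^{-5/2})\|w\|_{\mathcal B_{5/2}}$. Hence $\mathcal F'(\eta)\colon\mathcal B_{5/2}\to\mathcal B_{3/2}$ has norm at most $C(r^2+g)$. For $r$ and $g$ small, $\mathcal G\mathcal F$ is a contraction of the ball of radius $r$ which preserves odd functions. Its fixed point has norm $O(g)$. This is \eqref{e:eta}, and it gives $\se>0$.

Return to the original variables and fix $L$. The left-hand side of the first equation in \eqref{e:gap2} is a real analytic function of $(m,\eta)$ with values in $\mathcal B_{3/2}$, and we have just shown that its differential in $\eta$ is invertible. By the implicit function theorem, $m\mapsto\eta\in\mathcal B_{5/2}$ is analytic, and so is $I_L$.
\end{proof}

\subsection{Summation of the planar expansion}

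\begin{proposition}\label{p:planar}
For every $L$ and $m>0$ the limit $\cS^L(m)=\lim_{\eps\to0}\cS^{\eps,L}_{0,\infty}(m)$ exists. The function $\cS^L-I_L/2\pi$ is constant on $(m_*,\infty)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the limit $a\to0$.} Fix $\eps$ and $L$, and let the masses be large compared with $\|\mathsf B\|$. We work in the algebra generated by the plain shifts $T_\mu$ and by multiplication with translates of $\mathsf B$. The trace $\tau$ extends to it by $\tau(Y)=\Tr\varphi(Y(0,0))$. For $Y$ in this algebra, applying $\varphi$ to the kernel gives a convolution operator. If $\bar Y(k)$ is its symbol, then $a^{-2}\tau(Y)=\int_{[-\pi/a,\pi/a]^2}\Tr\bar Y(k)\,dk/(2\pi)^2$.

Let $D^0$ and $R^0$ correspond to trivial links. By \eqref{e:lich}, the symbol of $R^0$ is $O(\jb k^{-1})$ uniformly in $a$. As $a\to0$ it converges to $G^0(k)\sigma_1$, where $G^0=(i\omega+h_0(p))^{-1}$. In operator norm,
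\[
D-D^0=iP_0^+T_0^{-1}\mathsf B-iP_0^-\mathsf BT_0+o(1)\;.
\]
Hence the Neumann series for $R$ around $R^0$ converges uniformly in $a$. Up to $o(1)$, the symbol of each term is a sum, over non-crossing pairings, of integrals of bounded functions against copies of the finite measure $\hat{\mathsf C}(k)\,dk$. By bounded convergence, $\bar R(k)\to G(k)\sigma_1$, where $G$ is the sum of all planar graphs with propagator $G^0$, vertex $-i$ and covariance $\mathsf C$. Sorting the pairings by the partner of the first vertex gives
\begin{equation}\label{e:dyson}
G=(i\omega+h_0+\Xi)^{-1}\;,\qquad\Xi=\mathcal C_\eps G\;,
\end{equation}
where
\[
\mathcal C_\eps f(\omega,p)=2\kappa\int dq\,\nu_L(p-q)\int\frac{d\omega'}{2\pi}\,\hat\chi_\eps(\omega-\omega')f(\omega',q)\;.
\]
Note that $0\le\hat\chi_\eps\le1$, and that $\|\Xi\|_\infty=O(1/m)$ as $m\to\infty$.

The difference $(\sH^2+m^2)^{-1}-(\sH^2+m'^2)^{-1}$ is a multiple of a product of four resolvents, each of which is $R^0$ times a bounded operator. By H\"older's inequality, the momenta $|k|>r$ contribute at most $C(\int_{|k|>r}\jb k^{-4}dk)^{1/4}$ to $a^{-2}\tau$ of it. Since $(\sH^2+m^2)^{-1}=m^{-1}\Re R(m)$, we conclude that
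\begin{equation}\label{e:sdiff}
\cS^{\eps,L}_{0,\infty}(m)-\cS^{\eps,L}_{0,\infty}(m')=s_\eps(m)-s_\eps(m')\;,\qquad s_\eps(m)=\int\Big(\frac{\Re\Tr G\sigma_1}m-\frac2{\jb k^2}\Big)\frac{dk}{(2\pi)^2}\;,
\end{equation}
for all sufficiently large $m,m'$. The convergence of the last integral is shown in the next step.

\emph{Step 2: the limit $\eps\to0$.} Let $\ell=\lambda L$ and $m>4\ell$. We solve \eqref{e:dyson} uniformly in $\eps$. The inverse Fourier transform of $G^0$ in $\omega$ has norm at most $1$, and the mean of its two limits at $x_0=0$ is $h_0/2\Omega$. Hence $|\mathcal C_\eps G^0|\le\ell/2$, and $\mathcal C_\eps G^0$ converges pointwise to $\mathcal C_0G^0=\kappa\nu_L*(h_0/\Omega)$. On functions that are integrable in $\omega$ we define $\mathcal C_0$ by setting $\hat\chi_0=1$. If $|f|\le(\omega^2+m^2)^{-1}$, then $|\mathcal C_\eps f|\le\ell/4m$ for all $\eps\ge0$.

Write $G_\Xi=(i\omega+h_0+\Xi)^{-1}$. On the ball $\|\Xi\|_\infty\le\ell$ we have $|G_\Xi-G_{\Xi'}|\le2\|\Xi-\Xi'\|_\infty/(\omega^2+m^2)$. So $\Xi\mapsto\mathcal C_\eps G^0+\mathcal C_\eps(G_\Xi-G^0)$ maps this ball into itself, with Lipschitz constant at most $1/8$. For very large $m$ its fixed point is the one found in Step~1. The Picard iterates converge pointwise as $\eps\to0$, by dominated convergence, and therefore so does the fixed point.

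The iteration preserves the real span of $i,\sigma_1,\sigma_3$. Writing $\Xi=i\Xi_0+\Xi_1\sigma_1+\Xi_3\sigma_3$, the coefficient of $\sigma_1$ in $G$ is
\[
G_1=\frac{m+\Xi_1}{(\omega+\Xi_0)^2+(p+\Xi_3)^2+(m+\Xi_1)^2}=O(\jb k^{-2})\;.
\]
Hence $\Xi_1=\mathcal C_\eps G_1=O(\jb p^{-1})$, and $G_1/m-\jb k^{-2}=O(\jb k^{-2}\jb p^{-1})$. This bound is integrable and uniform in $\eps$, so $s_\eps(m)\to s_0(m)$. The same estimates hold for $m$ in a small complex neighbourhood of any point of $(4\ell,\infty)$, where the iterates are holomorphic. Thus $s_\eps$ is real analytic, and \eqref{e:sdiff} holds for all $m,m'>4\ell$. By Remark~\ref{r:normal}, $\cS^L$ exists, and $\cS^L-s_0$ is constant on $(4\ell,\infty)$.

\emph{Step 3: the fixed point at $\eps=0$.} Let $m>\max(4\ell,m_*)$, let $\n$ be given by Lemma~\ref{l:gap}, and put $\Xi=\kappa\nu_L*\n$. Then $\|\Xi\|_\infty\le\ell/4$, and $h_0+\Xi=(\se+\kappa L)\n$ by \eqref{e:gap}. Since $\se>0$, the principal value of $\int G_\Xi\,d\omega/2\pi$ is $\n/2$. So $\Xi$ is the fixed point for $\eps=0$. Integrating over $\omega$ in \eqref{e:sdiff} gives $s_0=I_L/2\pi$. Both $\cS^L$ and $I_L$ are analytic on $(m_*,\infty)$, which completes the proof.
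\end{proof}

\section{Integrability of the gap equation}\label{s:exact}

Fix $m>m_*$, where $m_*$ will be increased a finite number of times in a way that depends only on $\lambda$. We set
\[
M^2=m^2-\frac\lambda\pi\;,\qquad\alpha=\frac{\pi M^2}\lambda>0\;,\qquad h(t)=t\coth t\;.
\]
By \eqref{e:eta}, every sequence $L\to\infty$ has a subsequence along which $\theta_L$ converges uniformly and $\theta_L'$ converges weakly in $L^2$. Let $\theta$ be such a limit. It is odd and Lipschitz, and it satisfies \eqref{e:eta}. Along the subsequence,
\[
I_L(m)\to I=\int\big(m^{-1}\cos\theta-\jb p^{-1}\big)\,dp\;.
\]
We also have $\Lambda_L\n_L\to\Lambda\n$ weakly in $L^2$, where $\Lambda\n=\frac1\pi\,\mathrm{p.v.}\!\int\frac{\n'(q)}{p-q}dq$. Hence $h_0-\kappa\Lambda\n=\se\,\n$ almost everywhere, with $\se\ge0$. The aim of this section is to prove the following.

\begin{theorem}\label{t:trace}
There is a smooth function $\Phi$, depending only on $\lambda$, such that $I=\Phi(\alpha)$ for every $m>m_*$ and every limit $\theta$ as above. It satisfies
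\[
\Phi''(\alpha)=2\int_0^\infty\frac{h'(t)\coth t}{(\alpha+h(t))^3}\,dt\;.
\]
\end{theorem}

The proof is given at the end of the section. Unless stated otherwise, constants may depend on $m$.

\subsection{The Lax pair}

For $z\in\C\setminus\R$ define
\begin{equation}\label{e:F}
\F(z)=F_3(z)\sigma_3+F_1(z)\sigma_1=h_0(z)+\frac\kappa\pi\int\frac{\n'(q)}{q-z}\,dq\;.
\end{equation}
The function $\F-h_0$ belongs to the Hardy space $H^2$ of each half-plane. By the gap equation, the boundary values of $\F$ from above and below are
\begin{equation}\label{e:bv}
\F^\pm=\se\,\n\pm i\kappa\,\n'\;.
\end{equation}

\begin{lemma}\label{l:F}
One has $F_1^2+F_3^2=z^2+M^2$ and $|\F-h_0|\le m/10$. Uniformly in each half-plane, as $|z|\to\infty$,
\begin{equation}\label{e:Fasy}
F_3=z-\frac{2\kappa}{\pi z}+O(|z|^{-3/2})\;,\qquad F_1=m+O(|z|^{-3/2})\;.
\end{equation}
\end{lemma}

\begin{proof}
Since $\n^2=1$, the matrices $\n$ and $\n'$ anticommute, so $(\F^\pm)^2=\se^2-\kappa^2\theta'^2$. The function $f=F_1^2+F_3^2-z^2-M^2$ thus has the same boundary values from both sides, attained in $L^1_{\mathrm{loc}}$. It is therefore entire. It is bounded by $C\jb z(1+|\Im z|^{-1})$, so averaging the subharmonic function $|f|^{1/2}$ over unit discs shows that $f$ is a polynomial. Since $\int\n'=2\sigma_3$, we have $\F=h_0-2\kappa\sigma_3/\pi z+o(1/z)$ along the imaginary axis. Hence $f\to0$ there, and $f=0$.

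On the real line this gives $\se^2=p^2+M^2+\kappa^2\theta'^2$. Inserting this and \eqref{e:eta} into \eqref{e:bv}, we find that \eqref{e:Fasy} holds on the real line, and that $|\F^\pm-h_0|\le C/m$ with $C$ depending only on $\lambda$. The last bound extends to the half-planes by the Poisson formula. To extend \eqref{e:Fasy} to the upper half-plane, apply the inequality $\log|f|\le\text{(Poisson integral of $\log|f|$)}$ to the entries of the bounded function $\F-h_0+2\kappa\sigma_3/\pi(z+i)$. The lower half-plane follows from $\F(\bar z)=\F(z)^*$.
\end{proof}

For $\zeta\in\C$ we consider the linear equation
\begin{equation}\label{e:ode}
\Psi'(z)=-\zeta\,\F(z)\Psi(z)\;,\qquad\Psi=(\psi_1,\psi_2)^T\;,
\end{equation}
in each of the two half-planes. As $\F$ is locally bounded, solutions extend continuously to the real line, where they solve the equation with coefficient $\F^\pm$. The determinant of two solutions is constant.

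\begin{lemma}[Lax pair]\label{l:lax}
Let $c=2i\kappa\zeta$ and $K=1+c\,\n$. If $\Psi$ solves \eqref{e:ode} on $\R$ with coefficient $\F^+$, then $K\Psi$ solves it with coefficient $\F^-$.
\end{lemma}

\begin{proof}
From \eqref{e:bv} and $\n\n'=-\n'\n$ we get $K\F^+-\F^-K=2i\kappa\n'$. Hence $K'=\zeta(K\F^+-\F^-K)$.
\end{proof}

Equation \eqref{e:ode} has two further symmetries. Let $J=-i\sigma_2$. If $\Psi$ is a solution with parameter $\zeta$, then $J\Psi$ is a solution with parameter $-\zeta$. Since $\theta$ is odd, $F_3(-\bar z)=-\overline{F_3(z)}$ and $F_1(-\bar z)=\overline{F_1(z)}$. So $\sigma_3\overline{\Psi(-\bar z)}$ is a solution with parameter $\bar\zeta$.

\subsection{Scattering data}

Let $\Theta(z)=\frac12z^2+\frac12M^2\log z$, with the principal branch of the logarithm, and let $e_1,e_2$ be the standard basis of $\C^2$.

\begin{lemma}\label{l:jost}
Let $\Re\zeta\ge0$. In each closed half-plane there is a solution of \eqref{e:ode} such that
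\[
\Psi(z)=e^{-\zeta\Theta(z)}\big(e_1+o(1)\big)\qquad\text{as $|z|\to\infty$ with $\Re z\ge0$ and $\Re(\zeta z)\ge0$.}
\]
Its value at $z=0$ is continuous in $\zeta$, holomorphic for $\Re\zeta>0$, and bounded by $e^{C(1+|\zeta|)}$.
\end{lemma}

\begin{proof}
Let $T=1+mJ/2z$. By \eqref{e:Fasy}, $T^{-1}\F T=\Theta'\sigma_3+O(|z|^{-3/2})$ for $|z|\ge m$. The substitution $\Psi=e^{-\zeta\Theta}Tv$ gives $v'=\zeta\Theta'(1-\sigma_3)v+\mathcal Rv$ with $|\mathcal R|\le C(1+|\zeta|)|z|^{-3/2}$. We solve the Volterra equation
\[
v(z)=e_1-\int_z^{z+\infty}\operatorname{diag}\big(1,e^{2\zeta(\Theta(z)-\Theta(y))}\big)\,\mathcal R(y)\,v(y)\,dy
\]
along horizontal half-lines. If $\Re z\ge0$ and $\Re(\zeta z)\ge0$, then $\Re(\zeta y^2)$ and $|y|$ do not decrease along the half-line. So the exponential is bounded by $e^{\pi M^2|\zeta|}$, and by $1$ when $z$ is real. The Picard series converges and gives $v=e_1+O(|z|^{-1/2})$, with the stated dependence on $\zeta$. On the real line it gives $|v|\le e^{C(1+|\zeta|)}$. Gronwall's inequality on $[0,m]$ completes the proof.
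\end{proof}

Let $\PR(z;\zeta)$ be this solution in the upper half-plane, and set
\[
\PL(z;\zeta)=\sigma_3\overline{\PR(-\bar z;\bar\zeta)}\;,\qquad\cW(\zeta)=\det(\PL,\PR)\;.
\]
The function $\cW$ is continuous on $\Re\zeta\ge0$, holomorphic in the interior, and of exponential type. It satisfies $\cW(\bar\zeta)=\overline{\cW(\zeta)}$. For real $\zeta$ and imaginary $z$, the components of $\PR$ satisfy
\begin{equation}\label{e:Wreal}
\cW(\zeta)=2\Re(\bar\psi_1\psi_2)\;.
\end{equation}

\begin{lemma}\label{l:modulus}
Let $\xi>0$ and $c=2\kappa\xi$. Then
\[
|\cW(\pm i\xi)|^2=1-\frac{1-c}{1+c}\,e^{-2\alpha c}\;.
\]
\end{lemma}

\begin{proof}
Take $\zeta=-i\xi$, so that $c$ is the constant in Lemma~\ref{l:lax}. Let $\tilde\Psi(z)=J\PL(z;-\zeta)=\sigma_1\overline{\PR(-\bar z;\zeta)}$, which is a solution with parameter $\zeta$. As $p\to-\infty$,
\[
\PL=e^{i\xi\Theta(|p|)}e_1+o(1)\;,\qquad\tilde\Psi=e^{-i\xi\Theta(|p|)}e_2+o(1)\;.
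\]
Hence $\PR=\beta\,\PL+\cW\,\tilde\Psi$ with $\beta=\det(\PR,\tilde\Psi)$. Lemma~\ref{l:jost} applies in the whole first quadrant, so we can evaluate this determinant at $z=iy$ and let $y\to\infty$:
\[
\beta=\lim_{y\to\infty}\big(|\psi_1|^2-|\psi_2|^2\big)(iy)=e^{-\pi\xi M^2/2}=e^{-\alpha c}\;.
\]
Since $\F^-=(\F^+)^*$ and $\zeta$ is imaginary, Lemma~\ref{l:lax} shows that $\PR^*K\PR$ is constant on $\R$. We have $K\to1\pm c\sigma_3$ as $p\to\pm\infty$. Therefore $1+c=(1-c)\beta^2+(1+c)|\cW|^2$.
\end{proof}

\begin{lemma}\label{l:zeros}
The function $\cW$ has no zeros with $\Re\zeta>0$.
\end{lemma}

\begin{proof}
Suppose that $\cW(\zeta)=0$. By symmetry we may assume that $\zeta=|\zeta|e^{2i\phi}$ with $0\le\phi<\pi/4$. Then $\Psi^+=\PL$ is a multiple of $\PR$ and tends to zero at both ends of $\R$. Let $\Psi^-$ be the solution in the lower half-plane with boundary value $K\Psi^+$. It tends to zero at $+\infty$, so it is a multiple of the solution from Lemma~\ref{l:jost}.

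On the line $z=e^{-i\phi}s$, let $\Psi=\Psi^+$ for $s<0$ and $\Psi=\Psi^-$ for $s>0$. By Lemma~\ref{l:jost}, $\Psi\to0$ as $s\to\pm\infty$. For $s\ne0$,
\[
\partial_s\Psi=-|\zeta|\big(s\sigma_3+e^{i\phi}m\sigma_1+e^{i\phi}(\F-h_0)\big)\Psi\;.
\]
Since $\sigma_3$ anticommutes with $\sigma_1$, Lemma~\ref{l:F} gives
\[
\partial_s(\Psi^*\sigma_1\Psi)\le-2|\zeta|\,m\,\big(\cos\phi-\tfrac1{10}\big)|\Psi|^2\;.
\]
Hence $(\Psi^+)^*\sigma_1\Psi^+<0$ and $(\Psi^-)^*\sigma_1\Psi^-\ge0$ at $z=0$. On the other hand $\n(0)=\sigma_1$ and $\Re c=-2\kappa\Im\zeta\le0$. So at $z=0$,
\[
(\Psi^-)^*\sigma_1\Psi^-=(1+|c|^2)\,(\Psi^+)^*\sigma_1\Psi^++2(\Re c)\,|\Psi^+|^2<0\;,
\]
a contradiction.
\end{proof}

\subsection{Asymptotics of the Wronskian}

\begin{lemma}\label{l:large}
As $\zeta\to+\infty$, one has $\zeta^{-1}\log|\cW(\zeta)|\to\vartheta=M^2\big(\frac12+\log\frac2M\big)$.
\end{lemma}

\begin{proof}
Let $z_0=iM/2$. On the half-line $z_0+[0,\infty)$, the function $b=\sqrt{z^2+M^2}$ has real part bounded below by a positive constant. By Lemma~\ref{l:F} we can write $\F=b(\sigma_3\cos\phi+\sigma_1\sin\phi)$ with a complex angle $\phi$ that tends to $0$ at infinity. By \eqref{e:Fasy} and Cauchy's estimates, $\phi'=(F_3F_1'-F_1F_3')/b^2$ is integrable. Let $\Theta_*(z)=\int_0^zb-\vartheta/2$. An explicit integration shows that $\Theta_*-\Theta\to0$ at infinity.

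Write $\PR=e^{-\zeta\Theta_*}e^{\phi J/2}v$. Then $v\to e_1$ at infinity and $v'=\zeta b(1-\sigma_3)v-\frac12\phi'Jv$. The corresponding Volterra equation shows that $v$ is bounded uniformly in $\zeta$, then that $v_2=O(1/\zeta)$, and finally that $v_1=1+O(1/\zeta)$. At $z_0$ we have $\Re\Theta_*=-\vartheta/2$. So \eqref{e:Wreal} gives
\[
\cW(\zeta)=e^{\vartheta\zeta}\big(\sin\Re\phi(z_0)+O(1/\zeta)\big)\;.
\]
The number $\cos\phi(z_0)=F_3(z_0)/b(z_0)$ is imaginary, so $\sin\Re\phi(z_0)=\pm1$.
\end{proof}

The condensate appears in the opposite limit. We call a function of $(\zeta,m)$ \emph{inessential} if it has the form $f_0(\zeta)+m^2f_1(\zeta)$, where $f_0$ and $f_1$ depend on $\lambda$ but not on $m$ or $\theta$.

\begin{lemma}\label{l:small}
As $\zeta\downarrow0$, one has $\log|\cW(\zeta)|=\frac12\log\zeta+O(1)$ and
\[
\log|\cW(\zeta)|=\log m-\frac{2\kappa}\pi\,I\,\zeta+\text{inessential}+o(\zeta)\;.
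\]
\end{lemma}

\begin{proof}
Let $z=w/\sqrt\zeta$ with $w\in i+[0,\infty)$, and write $\sqrt\zeta F_3=w+\zeta f$ and $F_1=m(1+b)$. By \eqref{e:Fasy},
\begin{equation}\label{e:fb}
f=-\frac{2\kappa}{\pi w}+O(\zeta^{1/4}|w|^{-3/2})\;,\qquad b=O(\zeta^{3/4}|w|^{-3/2})\;.
\end{equation}
Integrating by parts in \eqref{e:F} gives
\[
b=\frac{\kappa\zeta}\pi\int\frac{m^{-1}\cos\theta(q)}{(\sqrt\zeta q-w)^2}\,dq=b_0(w,\zeta)+\frac{\kappa\zeta}\pi\Big(\frac I{w^2}+o(1)\Big)\;.
\]
Here $b_0$ is obtained by replacing $m^{-1}\cos\theta$ with $\jb q^{-1}$, so it does not depend on $m$ or $\theta$. The term $o(1)$ is bounded and tends to zero pointwise in $w$, by dominated convergence.

With $\psi_2=m\sqrt\zeta\,r\,\psi_1$, equation \eqref{e:ode} becomes
\begin{align}
\partial_wr&=2wr-\big(1+b-2\zeta fr-m^2\zeta(1+b)r^2\big)\;,\label{e:ric}\\
\partial_w\log\psi_1&=-w-\zeta f-m^2\zeta(1+b)r\;.\label{e:psi1}
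\end{align}
Let $\mathcal Ig(w)=\int_w^{w+\infty}e^{w^2-y^2}g(y)\,dy$. It maps functions that are $O(|w|^{-j})$ to functions that are $O(|w|^{-j-1})$, for $j\ge0$. Let $r_0=\mathcal I1=1/2w+O(|w|^{-3})$. For small $\zeta$, a contraction argument gives a solution of \eqref{e:ric} with $r=r_0+O(\zeta^{3/4}|w|^{-5/2})$. Inserting this bound back into the equation gives
\begin{equation}\label{e:r}
r=r_0+\mathcal I\Big[b+\zeta\Big(\frac{4\kappa}{\pi w}r_0-m^2r_0^2\Big)\Big]+O(\zeta^{5/4})\;.
\end{equation}
By \eqref{e:psi1}, the corresponding solution of \eqref{e:ode} tends to zero at infinity, so we can normalise it to be $\PR$. Recall that $M^2/2=m^2/2-2\kappa/\pi$. Integrating \eqref{e:psi1} and using \eqref{e:fb}, we obtain at $w=i$
\[
\log\psi_1=-\zeta\,\Theta(i/\sqrt\zeta)+m^2\zeta\int_i^{i+\infty}\Big(r_0-\frac1{2w}\Big)dw+O(\zeta^{5/4})\;.
\]
Thus $\log|\psi_1|$ is bounded, and it is inessential up to $o(\zeta)$.

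By \eqref{e:Wreal}, $\cW=2m\sqrt\zeta\,|\psi_1|^2\Re r$ at $w=i$. Since $\int_{\R+i}y^{-2}e^{-y^2}dy=-2\sqrt\pi$, we have
\[
\Re r_0(i)=\frac{\sqrt\pi}{2e}\;,\qquad\Re\mathcal I[w^{-2}](i)=-\frac{\sqrt\pi}e\;.
\]
All corrections to $r_0$ in \eqref{e:r} are $O(\zeta^{3/4})$, so we may linearise the logarithm. This gives $\log\Re r(i)=-\frac{2\kappa}\pi I\zeta+\text{inessential}+o(\zeta)$.
\end{proof}

\subsection{The trace formula}

\begin{proof}[Proof of Theorem~\ref{t:trace}]
The function $\cW$ is of exponential type and bounded on the imaginary axis. By the Phragm\'en--Lindel\"of theorem, $\log|\cW|\le C(1+\Re\zeta)$. By Lemma~\ref{l:zeros}, $\log|\cW|$ is harmonic, and by Lemma~\ref{l:modulus} it is continuous up to the boundary except at $0$. The Herglotz representation writes it as the Poisson integral of its boundary values, plus multiples of $\Re\zeta$ and $\Re(1/\zeta)$. The last term is absent by Lemma~\ref{l:small}, and the coefficient of $\Re\zeta$ is given by Lemma~\ref{l:large}. Hence, for $\zeta>0$,
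\begin{equation}\label{e:poisson}
\log|\cW(\zeta)|=\vartheta\zeta+\frac1\pi\int_0^\infty\frac{2\kappa\zeta}{c^2+4\kappa^2\zeta^2}\,\mathcal A(c)\,dc\;,\qquad\mathcal A(c)=\log\frac{2(c\cosh\alpha c+\sinh\alpha c)}{(1+c)\,e^{\alpha c}}\;.
\end{equation}
The function
\[
\mathcal A_*(c)=\mathcal A(c)-\log(1+\alpha)-\log2c+(1+\alpha)\,c\,\mathbf 1_{c<1}
\]
is $O(c^2)$ at the origin and $O(\log c)$ at infinity. Since $1+\alpha=\pi m^2/\lambda$, equation \eqref{e:poisson} gives
\[
\log|\cW(\zeta)|=\log m+\frac{2\kappa}\pi\,\zeta\Big(-\alpha\log\alpha+\int_0^\infty\mathcal A_*(c)\frac{dc}{c^2}\Big)+\text{inessential}+o(\zeta)\;.
\]
Compare this with Lemma~\ref{l:small}. We find functions $f_0,f_1$, depending only on $\lambda$, such that
\[
I-\alpha\log\alpha+\int_0^\infty\mathcal A_*(c)\frac{dc}{c^2}=\lim_{\zeta\downarrow0}\big(f_0(\zeta)+\alpha f_1(\zeta)\big)\;.
\]
As the limit exists for two different values of $\alpha$, both $f_0$ and $f_1$ converge. So $I=\Phi(\alpha)$ for a function $\Phi$ that depends only on $\lambda$, and
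\[
\Phi''(\alpha)=\frac1\alpha+\int_0^\infty\Big(\frac{1-c^2}{(c\cosh\alpha c+\sinh\alpha c)^2}-\frac1{(1+\alpha)^2c^2}\Big)dc\;.
\]

Let $\Gamma$ be the real line with a small indentation above the origin, and let $d(t)=t\cosh t+\alpha\sinh t$. The last integrand is even and regular, and $\int_\Gamma c^{-2}dc=0$. The substitution $t=\alpha c$ thus gives
\[
\Phi''(\alpha)=\frac1\alpha+\frac1{2\alpha}\int_\Gamma\frac{\alpha^2-t^2}{d(t)^2}\,dt\;.
\]
The identity
\[
\partial_t\,\frac{t\sinh t+\alpha\cosh t}{d(t)}=\frac{t^2-\alpha^2-\alpha}{d(t)^2}
\]
shows that $\int_\Gamma(\alpha^2-t^2)d^{-2}\,dt=-2-\alpha\int_\Gamma d^{-2}\,dt$. Since $d=(\alpha+h)\sinh t$, we conclude that
\[
\Phi''(\alpha)=-\frac12\int_\Gamma\frac{dt}{d(t)^2}=\frac12\int_\Gamma\frac{(\coth t)'}{(\alpha+h)^2}\,dt=\int_\Gamma\frac{h'\coth t}{(\alpha+h)^3}\,dt\;.
\]
The last integrand is even and regular at the origin, and the result follows.
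\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{t:cont}]
For $U(N)$ this is part of Proposition~\ref{p:reduce}. Brownian motion on $U(N)$ is the product of Brownian motion on $SU(N)$ and an independent phase, whose variance at time $t$ is $t/N^2$. In the temporal gauge, the $U(N)$ field is therefore the product of the $SU(N)$ field and an independent abelian field with coupling $\lambda/N^2$. It follows that the $SU(N)$ field is admissible with constants depending only on $\lambda$. We conclude by Proposition~\ref{p:compare} and Remark~\ref{r:normal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:law}]
Let $G=U(N)$. By Theorem~\ref{t:trace}, all limit points of $I_L(m)$ coincide, so $I_L(m)\to\Phi(\alpha)$ as $L\to\infty$ for every $m>m_*$. By Proposition~\ref{p:planar} and Remark~\ref{r:normal}, $\cS^L$ converges to a function $\cS^\infty$ of the form \eqref{e:stielt}, and $\cS^\infty-\Phi(\alpha)/2\pi$ is constant for $m>m_*$.

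Under the change of variables $E^2=\lambda(h(t)-1)/\pi$, definition \eqref{e:law} gives
\[
\frac{d\cN(E)}{E^2+m^2}=\frac1{2\pi}\,\frac{h'(t)\coth t}{\alpha+h(t)}\,dt\;.
\]
Hence $\partial_\alpha^2\cS=\Phi''/2\pi$, and $\cS^\infty-\cS$ is an affine function of $m^2$ for $m>m_*$. By analyticity this holds for all $m>0$. As $m\to\infty$, we have $\cS=O(\log m)$, and $\cS^\infty=O(\log m)$ because $I=-2\log m+O(1)$ by \eqref{e:eta}. Both functions vanish at $m=1$. Therefore $\cS^\infty=\cS$.

Proposition~\ref{p:reduce} now gives $\cS_{0,N}\to\cS$ as $N\to\infty$. By Theorem~\ref{t:cont}, $\cS_{a,N}\to\cS$ in any joint limit. By Remark~\ref{r:normal} and the continuity of $\cN$, it follows that $\cN_{a,N}(E)\to\cN(E)$.

By the factorisation in the previous proof, a Wilson loop expectation for $U(N)$ and the same one for $SU(N)$ differ by $O(N^{-2})$. So the two functions $\cS_{a,N}$ have the same limit for each fixed $a>0$. Theorem~\ref{t:cont} then gives the result for $SU(N)$.
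\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:chiral}]
As $E\to0$ we have $t\sim E\sqrt{3\pi/\lambda}$. So $\cN'$ is continuous on $[0,\infty)$ with $\cN'(0)=\pi^{-1}\sqrt{\lambda/3\pi}$, and it grows linearly. Hence $\Sigma(m)\to\frac\pi2\cN'(0)=\sqrt{\lambda/12\pi}$ as $m\downarrow0$.

For the second claim, fix $a$, $m$ and $n$. By Theorem~\ref{t:law} it is enough to show that $\limsup_Q|\Sigma^Q_{a,N}(m)-\Sigma_{a,N}(m)|\to0$ as $N\to\infty$. Let $\#Q$ be the number of sites of $Q$. By uniform approximation on $[-4/a,4/a]$, it suffices to prove that for every real polynomial $f$,
\begin{equation}\label{e:goal}
\lim_{N\to\infty}\limsup_{Q\uparrow\R^2}\big|\E_Q\,Y_Q-\tau f(\sH)\big|=0\;,\qquad Y_Q=\frac{\Tr f(\sH_Q)}{N\,\#Q}\;.
\end{equation}
Pack $Q$ with disjoint boxes $Q_i$ of $r\times r$ sites. The diagonal entries of $f(\sH)$ depend only on nearby links. So $Y_Q$ differs from the average $\bar Y$ of the $Y_{Q_i}$ by at most $C/r+o(1)$ as $Q\uparrow\R^2$, and $|\E Y_{Q_i}-\tau f(\sH)|\le C/r$. Both bounds are uniform in $N$.

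Under $\P$ the $Y_{Q_i}$ are independent, as one sees by integrating out the links that lie in no $Q_i$. In the temporal gauge, each $Y_{Q_i}$ is a fixed combination of normalised traces of words in independent variables with law $q_{\lambda a^2}$. It is therefore a Lipschitz function of these variables with constant $C_r/N$. On a manifold with non-negative Ricci curvature, a $1$-Lipschitz function $Y$ satisfies $\E\,e^{s(Y-\E Y)}\le e^{s^2t/2}$ under the law of Brownian motion at time $t$ \cite[Ch.~5]{BGL14}. This applies to products of copies of $G$, and gives
\[
\P\big(|\bar Y-\E\bar Y|>1/r\big)\le2\exp(-c_rN^2\,\#Q)
\]
for large $Q$, with $c_r>0$ independent of $N$. On the other hand $m^2\le\sH_Q^2+m^2\le16a^{-2}+m^2$, so $d\P_Q/d\P\le\exp(CN\,\#Q)$. For $N>C/c_r$, the $\P_Q$-probability of the same event thus tends to zero as $Q\uparrow\R^2$. Since $Y_Q$ is bounded and $r$ is arbitrary, this proves \eqref{e:goal}.
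\end{proof}

\appendix
\section{Symbolic index}

\begin{center}
\begin{tabular}{lll}
\toprule
Symbol & Meaning & Defined in\\
\midrule
$D$, $\sH$ & Wilson--Dirac operator and its self-adjoint form & \eqref{e:D}\\
$\cN$, $\cS$, $\Sigma$ & Mode number, its Stieltjes transform, condensate & Section~\ref{s:main}\\
$\tau$, $R(m)$ & Trace of a field, resolvent $(m+i\sH)^{-1}$ & Section~\ref{s:dirac}\\
$\eps$, $L$ & Cutoffs of the smooth field & \eqref{e:cov}\\
$\theta$, $\n$, $\se$ & Unknowns in the gap equation & \eqref{e:gap}\\
$\kappa$, $M^2$, $\alpha$ & $\lambda/4$, \ $m^2-\lambda/\pi$, \ $\pi M^2/\lambda$ & Section~\ref{s:exact}\\
$\F$, $K$ & Lax pair & \eqref{e:F}, Lemma~\ref{l:lax}\\
$\cW$ & Wronskian of the two Jost solutions & Section~\ref{s:exact}\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
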